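\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Analytic Birkhoff conjecture]
{Analytic Birkhoff conjecture for algebraic curves and for hypersurfaces in spaces of constant curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Birkhoff billiards in the Sphere, Hyperbolic space and Euclidean space of dimension $n$ which have $n-1$ commuting analytic integrals near a single tangent vector of the boundary. For $n=2$ we prove that an algebraic boundary with this property is a conic. This strengthens the theorems of Bialy--Mironov and Glutsyuk on polynomial integrals. For $n\ge3$ we prove that an analytic boundary with this property and with non-degenerate second fundamental form is a quadric. The Algebraic Birkhoff conjecture in higher dimensions follows. The obstruction in both cases is the divergence of the formal vector field which generates the billiard map.
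\end{abstract}

\maketitle

\section{Motivation and the results}

Birkhoff's conjecture predicts that ellipses are the only integrable convex billiard tables. Its algebraic version, in which the integral is polynomial in the velocity, was introduced by Bolotin \cite{B}. Developing an idea of Tabachnikov \cite{T}, Bialy and Mironov \cite{BM1,BM2} found strong restrictions on the dual curve of such a table. Glutsyuk \cite{G1} then completed the solution on all surfaces of constant curvature, and later treated rational integrals \cite{G2} and complex algebraic caustics \cite{G3}. In all these works an invariant object is given on the whole complexified phase space.

In the Euclidean plane, a recent preprint \cite{O} proves the conjecture for smooth closed curves of positive curvature with a full collar of closed caustics. In higher dimensions only quadrics have caustics \cite{Be,G4}, but the existence of a caustic is not a formal consequence of integrability there.

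In this paper integrability is assumed only near one point of the phase space. Let $\Sigma\subset\mathbb R^{n+1}$ be the unit sphere, the upper sheet of the hyperboloid or the hyperplane $\{x_{n+1}=1\}$, with its metric of curvature $K=1,-1,0$ respectively. A \emph{quadric} (a \emph{conic} if $n=2$) is the intersection of $\Sigma$ with a quadratic cone. Let $S\subset\Sigma$ be a connected real analytic hypersurface, not necessarily closed. Denote by $\mathcal M$ the manifold of unit vectors of $\Sigma$ based on $S$, and by $G\subset\mathcal M$ the hypersurface of vectors tangent to $S$.

Fix $v_0\in G$ on which the second fundamental form does not vanish. Near $v_0$ the billiard map $T$ is an analytic diffeomorphism of $\mathcal M$ which fixes $G$ pointwise. It preserves the pull-back $\omega$ of the symplectic form of the space of oriented geodesics, and $\omega$ is non-degenerate off $G$.

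\begin{definition}
The billiard is \emph{analytically integrable at $v_0$} if in some neighborhood of $v_0$ in $\mathcal M$ there are $n-1$ functionally independent $T$-invariant functions which are real analytic, or quotients of real analytic functions, and which Poisson commute off $G$.
\end{definition}

Independence is required only at generic points, and it may fail everywhere on $G$.

\begin{example}
The billiard in an ellipsoid of $\Sigma$ with distinct axes has $n-1$ independent commuting integrals, quadratic in the velocity (see \cite{V}). So it is analytically integrable at every $v_0$. An arbitrary hypersurface of revolution has $n-2$ such integrals, coming from the chain $O(2)\subset\dots\subset O(n-1)$. Hence the number $n-1$ cannot be lowered in the results below.
\end{example}

We first recall the known result on polynomial integrals. For $n=2$ we write $\gamma$ instead of $S$. The dual curve $\Gamma=\gamma\wedge\dot\gamma$ is regarded as a curve in $\mathbb CP^2$, and the \emph{absolute} is
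$$\Lambda=\{Q=0\},\qquad Q=x_1^2+x_2^2+Kx_3^2 .$$

\begin{theorem}[Bolotin, Bialy--Mironov, Glutsyuk]\label{old}
Let $\gamma$ be a smooth boundary arc of non-zero geodesic curvature, and let the billiard have a polynomial integral which is non-constant on $\{|v|=1\}$. Then $\Gamma$ lies on an irreducible algebraic curve $\tilde\Gamma$ \cite{B}, the singular and inflection points of $\tilde\Gamma$ lie on $\Lambda$ \cite{BM1,BM2}, and in fact $\gamma$ lies on a conic \cite{G1}.
\end{theorem}

Our main result is the following.

\begin{theorem}\label{main}
Let the billiard be analytically integrable at $v_0$.

{\rm(a)} If $n=2$ and $\gamma$ is an arc of an algebraic curve, then $\gamma$ lies on a conic.

{\rm(b)} If $n\ge3$ and the second fundamental form of $S$ is non-degenerate at the base point of $v_0$, then $S$ lies on a quadric.
\end{theorem}

Thus everything in Theorem \ref{old} after its first, elementary, assertion needs only a germ of an analytic integral. Part (b) needs no algebraic assumption at all. Analytic integrals cannot be replaced by $C^\infty$ ones, since these always exist locally \cite{M}. For polynomial integrals, however, it is enough that $S$ be smooth. Such integrals are polynomials in the components of the momentum $M=r\wedge v$, where $v\in T_r\Sigma$ (see \cite{Th}), so the following is the Algebraic Birkhoff conjecture in higher dimensions.

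\begin{corollary}\label{poly}
Let $n\ge3$, and let $S\subset\Sigma$ be a connected $C^\infty$ hypersurface with non-degenerate second fundamental form. Suppose that reflection in $S$ preserves $n-1$ polynomials in $M$ which are independent and Poisson commute on the space of oriented geodesics. Then $S$ lies on a quadric.
\end{corollary}

A local integral has no reason to extend far into the complex domain, so we extend another object. Let $T$ be any holomorphic map which in coordinates $(z,\varepsilon)$ has the form
\begin{equation}\label{form}
T(z,\varepsilon)=(z+O(\varepsilon),\ \varepsilon+O(\varepsilon^2)).
\end{equation}
The operator $T^*-1$ raises the order in $\varepsilon$. Therefore
$$W=\log T^*=\sum_{j\ge1}\frac{(-1)^{j-1}}{j}(T^*-1)^j$$
is a formal vector field, called the \emph{generator} of $T$. It is a power series in $\varepsilon$ whose coefficients are holomorphic on the part of $\{\varepsilon=0\}$ along which $T$ is defined. The construction commutes with changes of coordinates and with restriction to invariant submanifolds transversal to $\{\varepsilon=0\}$. We say that $W$ \emph{converges} at a point if it is holomorphic near that point. The billiard map has the form (\ref{form}) with $G=\{\varepsilon=0\}$, see Subsection \ref{hyp}.

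\begin{theorem}\label{conv}
If the billiard is analytically integrable at $v_0$, then $W$ converges at some real points of $G$ arbitrarily close to $v_0$.
\end{theorem}

At certain complex points the billiard map degenerates to a map of one variable. For these maps we prove divergence.

\begin{theorem}\label{model}
Let $\rho>1$, $\rho\ne2$, be rational, and let $\kappa\in\{0,1,\min(\rho,2)\}$. Let $\tau$ be the non-trivial involution of $(\mathbb C,0)$ preserving $(1+\rho u)(1+u)^{-\rho}$, and let $\sigma(u)=-u/(1+\kappa u)$. Then the generator of $g=\sigma\circ\tau$ diverges.
\end{theorem}

To state the geometric consequence we need some notation. For $n=2$, a local branch of $\tilde\Gamma$ is given in suitable affine coordinates by
\begin{equation}\label{branch}
x=z^q,\qquad y=z^p(1+O(z)),\qquad 1\le q<p,
\end{equation}
where $z$ is a local parameter on the normalization. We denote by $\iota$ the intersection multiplicity of the branch with $\Lambda$. For $n\ge3$ we use a central projection, in which geodesics are straight lines. We write $S$ as the graph of a function $f(x)$, $x\in\mathbb R^{n-1}$, and put
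$$B=D^2f_x(V,V),\qquad C=D^3f_x(V,V,V).$$

\begin{theorem}\label{local}
Let $S$ be as in part {\rm(a)} or {\rm(b)} of Theorem \ref{main}, and let $W$ converge at a real point of $G$ close to $v_0$.

{\rm(a)} If $n=2$, every branch of $\tilde\Gamma$ with $3\iota<2(p+q)$ has $(q,p)=(1,2)$.

{\rm(b)} If $n\ge3$, then $B$ divides $C$, as a polynomial in $V$, for all $x$ in a non-empty open set.
\end{theorem}

Several ingredients come from earlier work. The field $W$ is the Hamiltonian field of the formal interpolating Hamiltonian of Marvizi and Melrose \cite{MM}, suitably normalized. The dual billiard is that of \cite{BM1,BM2}. Its limits at the branches (\ref{branch}) are Glutsyuk's quasihomogeneous billiards, whose \emph{rational} integrability is decided in \cite{G2}. Propagating convergence by Bernstein's inequality is an idea used for normal forms by P\'erez-Marco \cite{P}, following Ilyashenko. Proving divergence by continuation of Fatou coordinates is classical, see \cite{Ba}.

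We now deduce the main theorem from Theorems \ref{conv} and \ref{local}.

\begin{proof}[Proof of Theorem \ref{main}]
(b) The Pick cubic form of a graph is proportional to the part of $C$ which is trace-free with respect to $B$. So it vanishes exactly where $B$ divides $C$. By the Maschke--Pick--Berwald theorem \cite[Ch.~II]{NS}, a connected non-degenerate smooth hypersurface of dimension at least two with zero Pick form lies on a quadric. This applies to an open piece of $S$, and by analyticity the quadric contains $S$.

(a) The absolute is a smooth conic or a pair of distinct lines. Hence a branch with $p\ne2q$ has $\iota\in\{0,q,p,2q,p+q\}$. It follows that
\begin{equation}\label{iota}
\begin{gathered}
p\neq2q,\ \ 3\iota<2(p+q)\ \Longrightarrow\ \iota\in\{0,q,\min(p,2q)\},\\
3\iota=2(p+q)\ \Longrightarrow\ p=2q.
\end{gathered}
\end{equation}
Let $d\geq2$ and $\mathfrak g$ be the degree and the geometric genus of $\tilde\Gamma$. The formulas of Pl\"ucker and B\'ezout \cite{GH}, with sums over all branches, read
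$$\sum(p+q-3)=3d+6\mathfrak g-6,\qquad\sum\iota=2d.$$
Therefore
\begin{equation}\label{count}
\sum\left(3-p-q+\tfrac32\iota\right)=6-6\mathfrak g .
\end{equation}
Call a branch exceptional if $3\iota\ge2(p+q)$. Such a branch contributes at least $3$ to (\ref{count}). By Theorem \ref{local}, any other branch has $p+q=3$ and contributes $3\iota/2$. Since $\tilde\Gamma$ meets $\Lambda$, the sum is positive. So $\mathfrak g=0$ and there are at most two exceptional branches.

If there is none, then $3d-6=0$. If there is one, then $3d-6=p+q-3\le2d-4$. In both cases $d=2$.

If there are two, each contributes exactly $3$, so $p_j=2q_j$ by (\ref{iota}). Pl\"ucker's formula gives $d=q_1+q_2$, and $p_j\le d$ forces $q_1=q_2=q=d/2$. Put these branches at $z=0,\infty$ on the normalization $\mathbb CP^1$. The linear forms on $\mathbb C^3$ give a three-dimensional space of polynomials in $z$ of degree at most $2q$. The tangent lines of the two branches and a line through both their centers show that this space contains $z^{2q}$, $1$ and $z^q$. So $\tilde\Gamma$ is again a conic, and then so is its dual.
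\end{proof}

Theorem \ref{conv} is proved in Section \ref{sconv}. In Section \ref{slocal} we derive Theorem \ref{local} from Theorem \ref{model}, which is proved in Section \ref{smodel}. Section \ref{spoly} contains the proof of Corollary \ref{poly}.

\section{Proof of Theorem \ref{conv}}\label{sconv}

We complexify $\mathcal M$ near $v_0$ and put $m=n-1$. Several times we shall move to a generic point of $G$, that is, off a proper analytic subset. Such a point can always be chosen real.

The Taylor coefficients of $\exp(tW)$ are polynomials in $t$, and for integer $t$ this map is $T^t$. Hence $W$ preserves every function and every form which $T$ preserves. In particular it preserves $\omega$ and the integrals $F_1,\dots,F_m$.

Near a generic point of $G$, the form $dF_1\wedge\dots\wedge dF_m$ is a power of $\varepsilon$ times a holomorphic form without zeros. The kernel of the latter defines a regular foliation with $m$-dimensional leaves. The form $\omega$ vanishes on the leaves, and $W$ is tangent to them.

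We claim that $G$ is a union of leaves. The formal form $i_W\omega$ is closed, non-zero, and vanishes on $G$. So $i_W\omega=d\mathcal H$ with
$$\mathcal H=\varepsilon^j(h(z)+O(\varepsilon)),\qquad j\ge1,\quad h\not\equiv0 .$$
A holomorphic field $Y$ tangent to the leaves satisfies $Y\mathcal H=\omega(W,Y)=0$. The coefficient of $\varepsilon^{j-1}$ in this identity gives $Y\varepsilon=0$ on $G$, as claimed.

Choose coordinates $(I_1,\dots,I_m,\vartheta_1,\dots,\vartheta_m)$ in which the leaves are $I=\mathrm{const}$ and $G=\{I_1=0\}$. Then $WI_j=0$, so $I_j\circ T=I_j$, and
$$\omega=\sum a_{jl}\,dI_j\wedge d\vartheta_l+\sum b_{jl}\,dI_j\wedge dI_l,\qquad\det(a_{jl})\not\equiv0 .$$
The forms $\sum_la_{jl}\,d\vartheta_l$ on the leaves are closed and $T$-invariant, because $\omega$ is. Hence $a_{jl}=\partial\phi_j/\partial\vartheta_l$ for holomorphic functions $\phi_j$, and $\phi_j\circ T-\phi_j=c_j(I)$ with holomorphic $c_j$. Thus $(T^*-1)^2\phi_j=0$, which gives
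$$\sum_la_{jl}\,W\vartheta_l=W\phi_j=c_j(I).$$
Near a generic point of $G$ the determinant is a power of $I_1$ times a unit. By Cramer's rule the series $W\vartheta_l$ converge there. This proves Theorem \ref{conv}.

\section{Proof of Theorem \ref{local}}\label{slocal}

\subsection{The case of hypersurfaces}\label{hyp}
Write a vector at the point $(x,f(x))$ as $(V,\,df_xV+\varepsilon)$. The normal line to $S$ in the metric of $\Sigma$ is spanned by $(\nu(x),\,df_x\nu(x)+1)$ for some analytic $\nu$. The billiard map is given by
$$x'=x+sV,\qquad\varepsilon'=df_{x'}V-df_xV-\varepsilon,\qquad V'=V+2\varepsilon'\nu(x'),$$
where $s$ is found from
$$\varepsilon=\frac{f(x+sV)-f(x)}s-df_xV=\frac{sB}2+\frac{s^2C}6+O(s^3).$$
These formulas define a lift $\hat T$ of $T$ to vectors of arbitrary length. It commutes with the dilations of $(V,\varepsilon)$.

Substitute $\varepsilon=B^2\eta$ and $s=B\lambda$, and let $B'$ be the value of $B$ at $(x',V')$. We get
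\begin{gather*}
\eta=\frac\lambda2+\frac{C\lambda^2}6+O(B\lambda^3),\qquad
\varepsilon'=B^2\Bigl(\frac\lambda2+\frac{C\lambda^2}3+O(B\lambda^3)\Bigr),\\
B'=B\bigl(1+C\lambda+O(B\lambda)\bigr).
\end{gather*}
Here $O(F)$ means $F$ times a function holomorphic near $\{\lambda=0\}$ for \emph{all} $V\in\mathbb C^{n-1}$. Since $\eta'=\varepsilon'/B'^2$, in the coordinates $(x,V,\eta)$ the map $\hat T$ is holomorphic and of the form (\ref{form}) along the whole of $\{\eta=0\}$. This includes the complex asymptotic directions $B=0$.

The function $u=2C\eta$ is invariant under dilations, while $\eta$ has degree $-3$. So the generator $\hat W$ of $\hat T$ satisfies
$$\hat Wu=\sum_{j\geq1}A_j(x,V)\eta^j,$$
where $A_j$ is entire in $V$ and homogeneous of degree $3j$. Hence $A_j$ is a polynomial in $V$.

Where $B\ne0$, the function $u$ is defined on $\mathcal M$ and $\hat Wu=Wu$. By assumption, therefore, $|A_j|\le R^j$ for some $R$, all $x$ in an open set and all $V$ in a complex ball $|V-V_1|\le\delta$. Bernstein's inequality, applied on complex lines through $V_1$, gives
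$$|A_j(x,V)|\le R^j\max(1,|V-V_1|/\delta)^{3j}.$$
So for these $x$ the series has a positive radius of convergence for every $V$.

Suppose that $B=0$ and $C\ne0$ at such a pair $(x,V)$. Then $x'=x$ and $V'=V$, and with $l=C\lambda$ we have
$$u=l+\frac{l^2}3,\qquad u'=\frac{l+2l^2/3}{(1+l)^2}.$$
Consequently
$$1+\tfrac32u=(1+l)(1+\tfrac l2),\qquad1-\tfrac32u'=\frac{1+l/2}{(1+l)^2},\qquad1-u'=\frac{1+u}{(1+l)^2}.$$
Thus $u\mapsto-u'$ preserves $(1+\frac32u)(1+u)^{-3/2}$, and $u\mapsto u'$ is the map of Theorem \ref{model} with $\rho=3/2$, $\kappa=0$. Its generator diverges, which is a contradiction.

Hence $C$ vanishes on the cone $\{B=0\}$. Since $B$ has rank $n-1\ge2$, it has no multiple factor, and so it divides $C$. This proves part (b).

\subsection{The case of algebraic curves}
By duality, a point of $\mathcal M$ near $v_0$ is a pair $(M,P)$, where $M\in\Gamma$ and $P$ lies on the tangent line at $M$. We have $T=\sigma\circ\tau$. The involution $\tau$ keeps $P$ and replaces $M$ by the second nearby point of tangency. The reflection $\sigma$ keeps $M$ and sends $M+\varepsilon\dot M$ to $M-\varepsilon\dot M$, where $Q(M)\equiv1$ \cite{BM1,BM2}. Equivalently, it is the projective involution of the tangent line which fixes $M$ and interchanges the two points on $\Lambda$. This description makes sense along the whole normalization $X$ of $\tilde\Gamma$.

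Take any point $o\in X$, with coordinates (\ref{branch}), and write
$$P=\Bigl(x+xu,\ y+x\frac{dy}{dx}u\Bigr),\qquad\rho=p/q,\qquad\kappa=\iota/q .$$

\begin{lemma}\label{chart}
In the coordinates $(z,u)$ the map $T$ is holomorphic at $(0,0)$ and has the form (\ref{form}). It preserves $\{z=0\}$ and acts there by the formula for $g$ in Theorem \ref{model}.
\end{lemma}

\begin{proof}
The function $Y(z,\mu)=z^{-p}y(z\mu^{1/q})$ is holomorphic near $(0,1)$, and $Y(0,\mu)=\mu^\rho$. The tangent at the point with abscissa $x\mu\neq x$ passes through $P$ if and only if
$$u=\frac{Y(z,1)-Y(z,\mu)+(\mu-1)Y_\mu(z,\mu)}{Y_\mu(z,\mu)-Y_\mu(z,1)}.$$
As $Y_{\mu\mu}(0,1)\ne0$, the right side is holomorphic, and we can solve for $\mu=1+2u+O(u^2)$. Then $\tau(z,u)=(z\mu^{1/q},\,(1+u)/\mu-1)$. It preserves the value of $y/x^\rho$ at $P$, which for $z=0$ equals $(1+\rho u)(1+u)^{-\rho}$.

Next, in our affine chart $Q(P)/Q(M)=1+\kappa_1u+\kappa_2u^2$, where
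$$\kappa_1=\frac{d\log Q(M)}{d\log x}=\kappa+O(z).$$
The reciprocals of the two roots have sum $-\kappa_1$. Hence $\sigma(z,u)=(z,-u/(1+\kappa_1u))$.
\end{proof}

\begin{lemma}\label{spread}
For every $o\in X$, the generator $W$ converges at $(z,u)=(0,0)$.
\end{lemma}

\begin{proof}
The functions $(x,u)$ attached to $o$ are regular coordinates for the pairs $(M,P)$ over $X\setminus Z$, where $Z$ is a finite set. Let $\sum f_ju^j$ be either $Wx$ or $Wu$. The $f_j$ are holomorphic on $X\setminus Z$.

At a point of $Z$ use its own coordinates $(\tilde z,\tilde u)$, in which $W$ has holomorphic coefficients by Lemma \ref{chart}. We have $u=\alpha\tilde u/(1+\beta\tilde u)$ with $\alpha\not\equiv0$ and $\beta$ meromorphic in $\tilde z$. Substitution shows that $f_j$ has a pole of order at most $N(j+1)$ there, with $N$ independent of $j$.

By assumption $|f_j|\le R^{j+1}$ on a closed disc $\Delta\subset X\setminus Z$. By the Riemann--Roch theorem there is a meromorphic function $h\not\equiv0$ on $X$ which vanishes on $Z$ and has its only pole at the center of $\Delta$. The maximum principle for $h^{N(j+1)}f_j$ on $X\setminus\Delta$ gives an exponential bound for $f_j$ on a small circle $|z|=\delta$ around $o$. The $f_j$ are holomorphic inside this circle by Lemma \ref{chart}, so the bound holds inside too.
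\end{proof}

Now let $3\iota<2(p+q)$. The two lemmas, together with (\ref{iota}) and Theorem \ref{model}, show that $p=2q$. Then $\iota<2q$, so $\kappa\in\{0,1\}$. It remains to exclude $q>1$.

If $q>1$, the Puiseux series $y=x^2+\dots$ has a first term $\delta x^s$, $\delta\neq0$, with non-integer exponent $s>2$. Consider the ring of series whose exponents in $x$ lie in $\mathbb Z_{\ge0}\cup[s-2,\infty)$. Those without the terms $x^0$ and $x^{s-2}$ form an ideal. Modulo this ideal,
$$Y=\mu^2+\delta x^{s-2}\mu^s,\qquad\kappa_1=\kappa .$$
The constructions of $T$ and $W$ respect the ring and the ideal. Therefore the terms $x^0$ and $x^{s-2}$ of $x^{-1}Wx$ and $Wu$ can be computed for the curve $y=x^2+\delta x^s$, with $\kappa_1\equiv\kappa$, to first order in $\delta$. Write the generator for this family as $W_0+\delta W_1+O(\delta^2)$, and let $T_0$ be the map for $\delta=0$. By Lemma \ref{spread}, both $W_0$ and $W_1$ converge.

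For $P=(P_1,P_2)$ put $H=(P_1^2-P_2)/P_1^\kappa$. This function is $\tau$-invariant, and
$$H=\frac{x^2u^2-\delta x^s(1+su)}{x^\kappa(1+u)^\kappa}.$$
A direct computation gives $H-H\circ\sigma=\delta D$, where
$$D=-2sx^su\quad(\kappa=0),\qquad D=(1-s)x^{s-1}\Bigl(1+u-\frac1{1+u}\Bigr)\quad(\kappa=1).$$
So $H\circ T-H=\delta\,D\circ T_0+O(\delta^2)$. It follows that $WH=\delta E+O(\delta^2)$, where $E$ is $x^{s-\kappa}$ times a \emph{convergent} series in $u$. Since $W$ commutes with $T^*$,
\begin{equation}\label{cohom}
E-E\circ T_0^{-1}=W_0D .
\end{equation}

Restrict this equation to the curve
$$x=\zeta,\ \ u=\frac1\zeta\quad(\kappa=0),\qquad\quad x=\zeta^2-1,\ \ u=\frac2{\zeta-1}\quad(\kappa=1).$$
It is a level curve of $H|_{\delta=0}$. On it $T_0$ acts by $\zeta\mapsto\zeta+2$, so $W_0=2\partial_\zeta$. Also $D=-2\Phi'(\zeta)$, where $\Phi=\zeta^s$ or $\Phi=(\zeta^2-1)^{s-1}$ respectively. Thus (\ref{cohom}) becomes
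$$E(\zeta)-E(\zeta-2)=-4\Phi''(\zeta).$$
Here $E$ is a power of $\zeta$ times a function holomorphic at infinity, so its derivatives of high order decay. Differentiating and summing, we obtain for large $N$
$$\sum_{j\in\mathbb Z}\Phi^{(N)}(\zeta+2j)=0 .$$
This holds for large $\Im\zeta$, and hence for all $\Im\zeta>0$.

If $\kappa=0$, exactly one term of the sum is unbounded as $\zeta\to0$. If $\kappa=1$, exactly two are unbounded as $\zeta\to1$, and their sum is asymptotic to the $N$-th derivative of
$$2^{s-1}\bigl(1+e^{i\pi(s-1)}\bigr)(\zeta-1)^{s-1}.$$
This is unbounded because $s\notin\mathbb Z$. In both cases we have a contradiction, and part (a) is proved.

\section{Proof of Theorem \ref{model}}\label{smodel}

Put $w=-1/u$. Then $\sigma(w)=\kappa-w$, and $\tau$ preserves a primitive of $dw/(w(w-1)(w-\rho))$. If $\rho>2$, let $r=\rho$. If $\rho<2$, let $r=\rho/(\rho-1)$ and take $(\rho-w)/(\rho-1)$ as the new $w$. In both cases we arrive at
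$$r>2,\qquad\sigma(w)=c-w,\qquad c\in\{0,\,1,\,2,\,r,\,r+1,\,2r\},$$
and $\tau$ is the involution at $w=\infty$ which preserves
$$L(w)=k\log w+\log(w-r)-r\log(w-1),\qquad k=r-1 .$$

Since $L'=kr/(w(w-1)(w-r))$, the function $L$ is a Schwarz--Christoffel map. It sends the upper half-plane $\mathbb H$ conformally onto the strip $-k\pi<\Im L<\pi$ slit along $(-\infty,0]$. The rays $(r,\infty)$ and $(-\infty,0)$ go to the upper and lower sides of the slit, and $(1,r)$ goes to the line $\Im L=\pi$. Define subsets of $\mathbb H$ by
$$A=\{\Im L>0\},\qquad J=\{\Im L=0\},\qquad U=\{|\Im L|<\pi\}.$$
The arc $J$ joins $1$ to $\infty$ and leaves $1$ at the angle $\pi/r$ to the positive direction. From the formula
$$\Im L=k\,\Im w\int_0^1\bigl(|w-r+ks|^{-2}-|w-s|^{-2}\bigr)\,ds$$
we see that in $\mathbb H$
\begin{equation}\label{sides}
\Im L>0\ \text{ if }\ \Re w\ge r/2,\qquad\Im L<0\ \text{ if }\ \Re w\le1 .
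\end{equation}

Put $\sigma^*(w)=c-\bar w$ and $\tau^*(w)=L^{-1}(\overline{L(w)})$. Then $\sigma^*\circ\tau^*$ continues $g$ to a univalent map $U\to\mathbb H$. It is continuous and injective on the closure $\overline A$, and locally biholomorphic at the points of $\overline U$ other than $0,1,r$. It maps $(r,\infty)$ increasingly onto $(c,\infty)$, and $(1,r)$ into $\mathbb H$. Moreover,
\begin{equation}\label{corner}
g(w)-c\sim\mathrm{const}\cdot(w-r)^{1/k}\quad\text{as }w\to r,\qquad\mathrm{const}>0 .
\end{equation}
At infinity $g(w)=w+c-\frac23(r+1)+O(1/w)$. The constant term is positive for $c\ge r$ and negative for $c\le2$.

Suppose that the generator $v(w)\partial_w$ of $g$ converges at infinity. Since $\sigma g\sigma=g^{-1}$, the involution $\sigma$ changes the sign of $dw/v$, so this form has no residue. A suitable primitive $t(w)$ is therefore meromorphic at infinity with a simple pole, is real on the real axis, and satisfies
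\begin{equation}\label{abel}
t\circ g=t+1,\qquad t\circ\sigma=-t,\qquad t\circ\tau=-1-t .
\end{equation}
We show that this is impossible.

\subsection{The cases $c=r+1$ and $c=2r$}
Let $A'$ be the union of $A$, its complex conjugate and $(r,\infty)$. By (\ref{sides}) and Schwarz reflection, $g$ maps $A'$ into itself. Its iterates form a normal family, and they tend to $\infty$ where $\Re w$ is large. So they tend to $\infty$ locally uniformly on $A'$. Hence $t_+=t\circ g^j-j$, with $j$ large, is a well defined locally univalent function on $A'$. It is real on $(r,\infty)$, and it equals $t$ near infinity in $\{\Re w>r/2\}$.

The analytic arc $\sigma^*J$ lies in this half-plane. By (\ref{abel}), $\Re t_+=1/2$ on the arc near infinity, and therefore on all of it. So $\Re t_+$ is constant on $g(\sigma^*J)$ as well.

If $c=2r$, the arc $\sigma^*J$ ends at $2r-1\in A'$ at the angle $\pi-\pi/r$. If $c=r+1$, it ends at $r$, and by (\ref{corner}) the arc $g(\sigma^*J)$ ends at $r+1\in A'$ at the angle $\pi/r$. But level curves of $\Re t_+$ meet $(r,\infty)$ orthogonally. This contradicts $r>2$.

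\subsection{The case $c=r$}
Put $a=k/r$ and $b=1/r$, so that $a>b$ and $a+b=1$. In the coordinate $Z=\log(w/(w-r))$ we have $\sigma(Z)=-Z$ and $e^{-L/r}=ae^{bZ}+be^{-aZ}$. Hence $\tau$ interchanges the points $Z=\ell(\theta)\pm\theta$, where
$$\ell(\theta)=\log\frac{b\sinh a\theta}{a\sinh b\theta}.$$
Let $F_\pm=\theta\pm\ell(\theta)$, and use $\theta=F_+^{-1}(Z)$ as a coordinate near $0$. Then $\tau(\theta)=-\theta$ and $g=F_+^{-1}\circ F_-$.

Consider the half-strip $\mathcal D=\{\Re\theta>0,\ |\Im\theta|<\pi/a\}$ and the open segment $I=(0,i\pi/a)$. The function $\ell$ is holomorphic in $\mathcal D$, commutes with conjugation, and behaves on the boundary as follows.
\begin{itemize}
\item On $I$ it is real and negative.
\item For $\theta=x+i\pi/a$, $x>0$, we have $0<\Im\ell<\pi$ and $\Re\ell\le\ell(x)\le(a-b)x$.
\item At the corners $\Re\ell\to-\infty$ and $\Im\ell$ stays bounded.
\item At infinity $\ell=(a-b)\theta+\log(b/a)+o(1)$.
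\end{itemize}
By the maximum principle, $F_-(\mathcal D\cup I)\subset\mathcal D$. On the other hand, all boundary values of $F_+$ lie outside $\mathcal D$. So all points of $\mathcal D$ have the same number of $F_+$-preimages in $\mathcal D$, and the behavior at infinity shows that this number is one. Thus $g$ continues to a holomorphic map $\mathcal D\cup I\to\mathcal D$.

The orbits of small positive $\theta$ tend to $0$. By normality, $g^j\to0$ locally uniformly on $\mathcal D$. So $t_+=t\circ g^j-j$ continues $t$ to $\mathcal D\cup I$. By (\ref{abel}), $\Re t_+=-1/2$ on $I$ near $0$, and hence on all of $I$.

For large $\Re\theta$ we have $g(\theta)=(b/a)\theta+\beta+o(1)$ with $\beta$ real. So the orbit of a far point of $\mathcal D$ enters a fixed compact subset of $\mathcal D$, after a number of steps which tends to infinity with $\Re\theta$. Therefore $\Re t_+\to-\infty$ as $\Re\theta\to+\infty$. But when $\theta\to i\pi/a$ along $I$, we have $\Re g(\theta)\to+\infty$ while $\Re t_+(g(\theta))=1/2$. This is a contradiction.

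\subsection{The cases $c=0$ and $c=1$}
We begin with a construction valid for $c\in\{0,1,2\}$. Change the sign of $t$ and let $\psi$ be the inverse germ. Then $\psi(t)/t$ has a positive limit at infinity, and
\begin{equation}\label{psi}
\psi(t-1)=g(\psi(t)),\qquad\psi(-\bar t)=\sigma^*\psi(t),\qquad\psi(1-\bar t)=\tau^*\psi(t).
\end{equation}
Put $\Pi_y=\{\Re t\ge1/2,\ \Im t\ge y\}$.

\begin{lemma}\label{ext}
The germ $\psi$ extends to a continuous map $\overline{\mathbb H}\to\overline U$ which satisfies (\ref{psi}) in $\mathbb H$ and maps $\mathbb H$ locally biholomorphically into $U$. It maps $\Pi_0$ into $\overline A$. For $t\in\Pi_0$, we have $\psi(t)\in\overline J$ if and only if $\Re t=1/2$.
\end{lemma}

\begin{proof}
Call $y\ge0$ admissible if the first equation of (\ref{psi}) continues $\psi$ from right to left to a continuous map $\Pi_y\to\overline A$. Large $y$ are admissible. The infimum $y$ of the admissible values is admissible too, since $g$ is continuous on the closed set $\overline A$.

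For this $y$ the map $\psi$ is defined on $\Pi_y-1$, and it is injective there because $g$ is injective on $\overline A$. At points with $\Im t>0$ it takes values in $\mathbb H$ and is locally biholomorphic. By analytic continuation, the second equation of (\ref{psi}) holds for $|\Re t|\le1/2$, and the third for $1/2\le\Re t\le3/2$. In particular $\psi(t)\in\overline J$ when $\Re t=1/2$.

Suppose that $\psi(t)\in\overline J$ and $\Re t>1/2$. If $\Re t\le3/2$, then $\psi(1-\bar t)=\psi(t)$, contrary to injectivity. Otherwise $\sigma^*\psi(t)=\psi(t-1)\in\overline A$. By (\ref{sides}) this forces $c=2$ and $\psi(t)=1=\psi(t-1)$, again contrary to injectivity.

Now suppose $y>0$. The function $\Im L\circ\psi$ vanishes on the left side of $\Pi_y$, with non-zero differential, and is positive on the rest of $\Pi_y$. So a slightly smaller $y$ is admissible, a contradiction. Hence $y=0$. The second equation of (\ref{psi}) now extends $\psi$ to $\overline{\mathbb H}$. For $\Re t\le1/2$ it gives $\psi(t)=\tau^*\psi(1-\bar t)$, so $\psi(\mathbb H)\subset U$, and (\ref{psi}) holds throughout $\mathbb H$.
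\end{proof}

Follow $\psi$ along the real axis from $+\infty$ to the left. Since $\psi(1/2)\in\overline J$, the recursion reaches the value $r$ at a point $t_0+1>1/2$. Then $\psi$ maps $(t_0,\infty)$ onto $(c,\infty)$, analytically and with positive derivative. By (\ref{corner}),
\begin{equation}\label{sing}
\psi(t)-c\sim\mathrm{const}\cdot(t-t_0)^{1/k},\qquad\mathrm{const}>0 .
\end{equation}

Let $c=0$ or $c=1$. Then $\psi(t_1)=1$ for some $t_1\ge t_0$. Lemma \ref{ext} excludes $t_1>1/2$. It also excludes $t_1<1/2$, for then $\psi(1/2)$ would be real and greater than $1$. So $t_1=1/2$, and $\psi$ maps the vertical ray at $t_1$ into $J$. The image of this ray leaves $1$ at the angle $\pi/2$ if $c=0$, and at the angle $\pi/(2k)$ if $c=1$. Neither angle equals $\pi/r$, because $r>2$.

\subsection{The case $c=2$}
Now $t_0>1/2$, since $\psi(1/2)\notin[2,\infty)$. By the recursion, $\psi$ maps $[-1/2,t_0)$ into $\mathbb H$. It is analytic there except at the points $t_0-j$, $j\in\mathbb N$, where it has the exponent $1/k$ of (\ref{sing}). Exactly one of these points lies in $(-1/2,1/2]$, and by the symmetry in (\ref{psi}) it is $0$ or $1/2$. So $N=2t_0\ge2$ is an integer.

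The orbit $w_j=\psi(t_0-j)$ goes from $w_0=2$ to $w_N=0$ through points of $\mathbb H$. The map $g$ is locally biholomorphic at $w_0,\dots,w_{N-1}$. Hence
\begin{equation}\label{ret}
\psi(-t_0+s)=g^N(\psi(t_0+s))
\end{equation}
for small $s\in\mathbb H$, where $g^N$ is a biholomorphic germ at $2$.

\smallskip
\emph{Suppose that $k$ is not an integer}, and let $b\ge2$ be its denominator. The function $F(s)=\exp L(\psi(t_0+1+s))$ is real analytic with a simple zero at $s=0$. Near $w=0$ we have $e^{L/k}=\chi(w)$, where $\chi$ is a real analytic local coordinate. By (\ref{psi}), for small $s\in\mathbb H$,
$$F(s)^{1/k}=\chi(2-\psi(t_0+s)),\qquad F(-s)^{1/k}=\chi(\psi(-t_0+s)).$$
So by (\ref{ret}) the ratio $F(-s)/F(s)$ is a convergent power series in $F(s)^{1/k}$. It is also a power series in $F(s)$, with real coefficients and constant term $-1$. Comparing exponents, we see that it is a real series in $F(s)^b$.

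Consider the arc issuing from $t_0+1$ on which $\Im L(\psi(t))=\pi/b$. On it $F^b$ is real, so near $t_0+1$ the ratio is negative. This means that
\begin{equation}\label{ray}
\Im L(\psi(t-N-1))=\pi/b-\pi .
\end{equation}
Prolong the arc as far as possible in the interior of $\Pi_0$, as a lift of the line $\Im L=\pi/b$. The identity (\ref{ray}) persists by analyticity. The arc has a limit point $t_*\in\partial\Pi_0\cup\{\infty\}$ with $\psi(t_*)\in A\cup\{1\}$. Since $\psi$ maps the left side of $\Pi_0$ into $J$ and $[t_0,\infty]$ onto $[2,\infty]$, we have $t_*\in(1/2,t_0)$. But then $t_*-N-1<-t_0$, so $\psi(t_*-N-1)$ is a negative real number. There $\Im L=0$, which contradicts (\ref{ray}).

\smallskip
\emph{Suppose that $k\ge2$ is an integer.} We use the coordinate $z=w-1$. Then $z_0=1$, $z_N=-1$, $z_{N-j}=-\bar z_j$, and
$$\varphi(z):=e^L=\frac{(z+1)^k(z-k)}{z^{k+1}},\qquad\varphi(-g(z))=\varphi(z).$$
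Differentiation gives $g'=\bigl(\frac{z+1}{g-1}\bigr)^{k-1}\bigl(\frac gz\bigr)^{k+2}$. Take $z=\psi(t)-1$, $t\in\mathbb H$. By continuation from infinity,
\begin{align*}
&k\arg(z+1)+\arg(z-k)-(k+1)\arg z\\
&\qquad=k\arg(g-1)+\arg(g+k)-(k+1)\arg g,\\
&\arg\psi'(t-1)-\arg\psi'(t)\\
&\qquad=(k-1)\bigl(\arg(z+1)-\arg(g-1)\bigr)+(k+2)(\arg g-\arg z).
\end{align*}
Here $\arg\psi'$ is the branch vanishing at infinity, and the other arguments lie in $(0,\pi)$. By (\ref{sing}) and symmetry, $\arg\psi'(\pm t_0+is)\to\mp(1-1/k)\pi/2$ as $s\downarrow0$. Put
$$\alpha(z)=\arg\frac{1+z}{1-z}\in(0,\pi),\qquad S_1=\sum_{j=1}^{N-1}\alpha(z_j),\qquad S_2=\sum_{j=1}^{N-1}\alpha(z_j/k).$$
Sum each of the two identities over $t=t_0-j+is$, $0\le j<N$, and let $s\downarrow0$. With the integer $m=(k-1)(N-1)-2$, the results are
$$kS_1-S_2=m\pi,\qquad(k-1)S_1=(m-1/k)\pi .$$
Hence $S_1-S_2=\pi/k$ and $(k-1)S_2=(m-1)\pi$. Since $S_2>0$, we get $S_2\ge\pi/(k-1)$, and so
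\begin{equation}\label{ratio}
S_1/S_2\le2-1/k .
\end{equation}

We claim that $|z_j|\le1$ for all $j$. By symmetry it suffices to take $j\le N/2$, and then $\Re z_j\ge0$. Let $R$ be the maximum of $|\varphi|$ on the unit circle, where $|\varphi|^2=(2+2\Re z)^k(1+k^2-2k\Re z)$. As $\varphi$ is a polynomial in $1/z$, we have $|\varphi|<R$ for $|z|>1$. For $|z|\le1$ and $\Re z\ge0$ we have $|\varphi(z)|\ge|\varphi(-z)|$, because
$$\Bigl|\frac{1+z}{1-z}\Bigr|\ge\Bigl|\frac{k+z}{k-z}\Bigr|\ge1 .$$
So for $j+1\le N/2$, the inequality $|\varphi(z_j)|\ge R$ implies both $|z_{j+1}|\le1$ and $|\varphi(z_{j+1})|\ge R$. If $k\ge3$, then $R=|\varphi(1)|$ and the induction starts at $j=0$. If $k=2$, then $R^2=27$, and the equation $\varphi(-z_1)=-4$ gives $z_1=(5+i\sqrt{15})/10$. Here $|z_1|<1$ and $|\varphi(z_1)|^2=216$, so the induction starts at $j=1$. The claim follows.

On the upper unit semicircle $\alpha(z)=\pi/2$ and $\alpha(z/k)\le2\arctan(1/k)\le2/k$. Both functions are bounded and harmonic in the half-disc and vanish on its diameter. Hence $\alpha(z)\ge\frac{\pi k}4\alpha(z/k)$ in the half-disc. This gives $S_1/S_2\ge\pi k/4>2-1/k$, contradicting (\ref{ratio}). The proof of Theorem \ref{model} is complete.

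\section{Proof of Corollary \ref{poly}}\label{spoly}

It suffices to show that every open subset of $S$ contains an analytic open piece. Indeed, by Theorem \ref{main} the Pick form then vanishes on a dense set, hence everywhere, and the Maschke--Pick--Berwald theorem applies to $S$.

Let $\Psi=(\Psi_1,\dots,\Psi_{n-1})$ be the integrals. Let $\mathcal E$ be the set of pairs $(x,N)$, where $N$ is a line in $T_x\Sigma$ and the reflection along $N$ preserves $\Psi$ on the unit sphere at $x$. This set is semialgebraic, and it contains the normal lines $(x,N_x)$ of $S$.

Suppose that $N_x$ is not isolated in the fiber $\mathcal E_x$ for all $x$ in an open set $S_0\subset S$. Then $\mathcal E_x$ contains an arc issuing from $N_x$, and hence a line whose angle with $N_x$ is incommensurable with $\pi$. So $\Psi$ is invariant under all rotations of a plane containing $N_x$. Such a rotation carries any given unit vector into $T_xS$. Thus $\Psi(G)$ contains the values of $\Psi$ on all geodesics meeting $S_0$, and therefore it has interior points.

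On the other hand, every $v\in G$ is a critical point of $\Psi|_G$. To see this, we may assume that the $d\Psi_j$ are independent at the geodesic of $v$. Let $\xi$ be the variation of this geodesic obtained by turning $v$ towards the unit normal $\mathbf n$. Invariance under reflection gives $d\Psi(\xi)=0$. The kernel of $d\Psi$ is spanned by the Hamiltonian fields of the $\Psi_j$, so $\omega(\xi,\cdot)$ is a non-trivial combination of the $d\Psi_j$. But $\omega(\xi,\cdot)=\pm\langle\mathbf n,dx\rangle$ vanishes on $T_vG$. So $v$ is critical, and we have a contradiction with Sard's theorem.

The pairs which are isolated in their fibers form a semialgebraic set with finite fibers. It is a finite union of graphs of analytic line fields over analytic submanifolds of $\Sigma$. The rest of $\mathcal E$ is a finite union of locally closed sets. By the above, every open subset of $S$ contains an open piece whose normal lines lie in one of the graphs. If the base of this graph has dimension $n-1$, the piece is open in the base. If it has dimension $n$, the piece is an integral hypersurface of an analytic field of hyperplanes. In both cases the piece is analytic. This proves Corollary \ref{poly}.

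\begin{remark}
Theorem \ref{main} does not cover non-algebraic analytic curves. Convergence is propagated along the compact curve $X$ when $n=2$, and along the projectivized tangent space of $S$ when $n\ge3$. For a general analytic arc neither is available, and we do not know whether the conclusion remains true.
\end{remark}

\end{document}
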